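\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand\A{\mathcal{A}}
\newcommand\K{\mathbb{K}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\kk{\Bbbk}
\newcommand\one{\mathbf{1}}
\newcommand\bF{\mathbf{F}}
\newcommand\bI{\mathbf{I}}
\newcommand\bU{\mathbf{U}}
\newcommand\cC{\mathcal{C}}
\newcommand\cW{\mathcal{W}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\QSB{\mathcal{QSB}}
\newcommand\fso{\mathfrak{so}}
\newcommand\Sgo{\mathsf{S}}
\newcommand\Vgo{\mathsf{V}}
\newcommand\md{\textup{-mod}}
\newcommand\cu{{\cup}}
\newcommand\ca{{\cap}}
\newcommand\qbinom[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kar}{Kar}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theo}{Theorem}[section]
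\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{The spinor web category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We present, by generators and relations, the monoidal category generated by the spin module of $U_q(\fso(N))$, or by the two half-spin modules when $N$ is even. The presentation holds over every commutative ring and for every invertible value of $q^{1/2}$, and the morphism spaces have bases indexed by staircase plane partitions. We deduce a solution of Kuperberg's presentation problem in type $D$, and we determine exactly when the idempotent completion is the category of all tilting modules. We also show that the kernel of the incarnation functor on the quantum spin Brauer category of McNamara and Savage is generated by one explicit morphism.
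\end{abstract}

\subjclass[2020]{18M15, 18M30, 17B37, 20G42}
\keywords{Quantum group, spin module, web, tilting module, iquantum group, second fundamental theorem}

\maketitle

\section{Introduction}

The two fundamental theorems of invariant theory together amount to a presentation of a monoidal category. For the orthogonal group, the first says that the functor from the Brauer category to the category of modules is full, and the second gives generators for its kernel \cite{LZ15}. Neither theorem sees the spin module. To include it in the quantum setting, McNamara and Savage \cite{MS25} defined the quantum spin Brauer category and, over $\mathbb{C}(q^{1/4})$, a functor
\begin{equation} \label{MSfunctor}
    \bF \colon \QSB(N) \to U_q(N)\md.
\end{equation}
Here $U_q(N)$ is $U_q(\fso(N))$ for odd $N$ and $U_q(\fso(N)) \rtimes \Z/2\Z$ for even $N$. They proved that $\bF$ is full, and that it reaches every module after one passes to a quotient and splits idempotents. On a subcategory without spin--spin crossings, they identified the kernel with the negligible morphisms. They left open the explicit description of the kernel.

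This paper supplies that description. It also proves both fundamental theorems for the spin and half-spin modules with no condition on the ground ring or on $q$. Let $N \ge 3$, and let $\kk$ be any commutative ring with a unit $q^{1/2}$. We define the \emph{spinor web category} $\cW(N)$ by finitely many relations, each with at most six boundary points, and we construct a monoidal functor
\begin{equation} \label{ourfunctor}
    \bI \colon \cW(N) \to U_\kk(\fso(N))\md
\end{equation}
to modules over Lusztig's divided power form. Our main result, Theorem~\ref{main}, is that \emph{$\bI$ is always full and faithful}. The same theorem gives an explicit basis of every morphism space.

When $\kk$ is a field, $\bI$ identifies the additive Karoubi envelope of $\cW(N)$ with a category of tilting modules. We show in Theorem~\ref{tilt} that all tilting modules occur if and only if
\begin{equation} \label{range}
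    q^{N-2i} \ne -1 \qquad \text{for all integers $i$ with } 2 \le i < N/2.
\end{equation}
For example, at $q=1$ this presents the tilting modules of $\mathrm{Spin}(N)$ in every characteristic other than two. For generic $q$, we obtain a presentation of the category generated by the fundamental modules in types $B$ and $D$ (Corollary~\ref{spider}). Finally, in Theorem~\ref{kernel} we prove that the kernel of \eqref{MSfunctor}, on the whole braided category $\QSB(N)$, is generated by a single relation. It is a quantum Fierz identity, which decomposes the identity of two spin strands into exterior powers.

The problem of presenting the category generated by the fundamental modules is due to Kuperberg, who solved it in rank two \cite{Kup96}. It was solved in type $A$ in \cite{CKM14} and in type $C$ in \cite{BERT21}. The closest earlier work to ours is that of Bodish, Elias, and Rose \cite{BER26}, who solved it in type $B$ over $\mathbb{C}(q)$. Thus, for odd $N$ and generic $q$, a presentation was already known, and ours is a different one. To our knowledge, the type $D$ case is new even for generic $q$ (it is noted in \cite[\S1.1]{BER26} that the $D_4$ category had not appeared), and so are the integral presentation and basis in general rank. Without spinors, orthogonal webs were treated for generic $q$ in \cite{BoW25}, and for $q=1$ in characteristic not two in \cite{BT25}.

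Several of our tools come from earlier papers. The operator $B$ and its cubic relation are due to Wenzl \cite{Wen12,Wen20}, who used them to prove first and second fundamental theorems for the algebras $\End(S^{\otimes \ell})$ when $q$ is not a root of unity. The divided powers of $B$ were introduced in \cite{BER24} in type $B$, and they appear in the discussion of web bases in \cite[\S1.2]{BER26}. In type $D$ they are the idivided powers of \cite{BaW18,BeW18}. Reducing diagrams by a triangle move is the method of Yang--Baxter relation planar algebras \cite{Liu15}. Proving independence by triangularity with respect to dominant paths is familiar from \cite{Wes08,Fon12,Eli15}. For the combinatorics of these paths in type $B$, see \cite{PPSS22,HKP26}. The main new step is the straightening argument of Proposition~\ref{span}, which never divides by a scalar.

Two limitations should be stated. Some coefficients in the definition of $\cW(N)$ are structure constants of a rank two iquantum group. We prove that they are Laurent polynomials, computable from a triangular linear system, but we do not give a closed formula for them. They are not needed when enough quantum integers are invertible (Corollary~\ref{simple}). Also, we prove Theorem~\ref{kernel} only over the field used in \cite{MS25}.

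\section{The spinor web category}

In this section we define the category $\cW(N)$. We fix $N \ge 3$ and write $N=2n+1$ (type $B$) or $N=2n$ (type $D$). Let
\[
    \A = \Z[v^{\pm 1}],\qquad \K = \mathbb{Q}(v),\qquad q = v^2,\qquad p = -q,
\]
and let $\kk$ be a commutative $\A$-algebra. We put $[k] = (q^k-q^{-k})/(q-q^{-1})$ for $k \in \frac12 \Z$. For $k \in \Z$, the same expression in $p$ is $[k]_p = (-1)^{k-1}[k]$. Define
\begin{align*}
    \beta_y &= (-1)^y [y+\tfrac12], & \theta_k &= -vp^{k-1}, & d_k &= \textstyle\prod_{i=1}^k (\theta_i+\theta_i^{-1}) && \text{in type } B, \\
    \beta_y &= [y]_p, & \theta_k &= p^{k-1}, & d_k &= \textstyle\prod_{i=2}^k (\theta_i+\theta_i^{-1}) && \text{in type } D.
\end{align*}
In both types, $\beta_y - \beta_0 \in \A$ for $y \in \Z$, and
\begin{gather}
    \beta_k = p^{\mp 1} \beta_{k-1} + \theta_k^{\pm 1}, \label{beta} \\
    z^2 + [2]\beta_y z + \beta_y^2 - 1 = (z-\beta_{y+1})(z-\beta_{y-1}). \label{quad}
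\end{gather}

\subsection{Divided powers}

Let $\bU$ be the $\K$-algebra with generators $B_1,B_2$ and relations
\begin{equation} \label{cubic}
    B_i^2 B_j + [2] B_i B_j B_i + B_j B_i^2 = B_j,\qquad \{i,j\} = \{1,2\}.
\end{equation}
This is the algebra $U'_p(\fso_3)$ of \cite{GK91}. In type $D$, we enlarge $\bU$ by commuting idempotents $P_i^\eta$, $\eta \in \Z/2\Z$, satisfying
\begin{equation} \label{parity}
    P_i^0 + P_i^1 = 1,\qquad B_i P_i^\eta = P_i^\eta B_i,\qquad B_j P_i^\eta = P_i^{\eta+1} B_j.
\end{equation}
Let $\cZ$ and $\cZ_\A$ be the spans of the $P_1^\eta P_2^{\eta'}$ over $\K$ and $\A$, respectively. In type $B$, let $\cZ = \K$ and $\cZ_\A = \A$.

We omit the subscript $i$ from formulas that involve only one index. In type $B$, define
\begin{equation} \label{dpB}
    X^{(k)} = \varphi_k(B),\qquad \varphi_k(z) = \frac{1}{[k]_p!} \prod_{y=0}^{k-1} (z-\beta_y).
\end{equation}
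In type $D$, let $h_0=1$ and
\[
    g_k(z) = \frac{1}{[k]_p!} \prod_{l=1}^{k} (z-\beta_{k+1-2l}),\qquad
    h_{k+1}(z) = \frac{z g_k(z)}{[k+1]_p},\qquad k \ge 0,
\]
and define
\begin{equation} \label{dpD}
    X^{(k)} = G^{(k)} + H^{(k)},\qquad G^{(k)} = g_k(B) P^{k+1},\qquad H^{(k)} = h_k(B) P^k.
\end{equation}
All of these are zero for $k<0$. In both types, $X^{(0)}=1$ and $X := X^{(1)} = B - \beta_0$. In terms of $X$, relation \eqref{cubic} reads
\begin{equation} \label{cubicX}
    X_i^2 X_j + [2] X_i X_j X_i + X_j X_i^2 =
    \begin{cases}
        -(v+v^{-1})(X_i^2 + X_iX_j + X_jX_i) - 2X_i & (B), \\
        X_j & (D).
    \end{cases}
\end{equation}

\begin{lem} \label{constants}
    Let $\{i,j\}=\{1,2\}$ and $a,b,c \in \N$. There are elements $\gamma^{ac}_s \in \cZ$, not involving the $P_j^\eta$, and $\Gamma^{abc}_{rst} \in \cZ$ such that
    \begin{gather}
        X_i^{(a)} X_i^{(c)} = \sum_{s \le a+c} X_i^{(s)} \gamma^{ac}_s, \label{bigon} \\
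        X_j^{(a)} X_i^{(b)} X_j^{(c)} = \sum_{\substack{r \le s \le a+c \\ r+t \le b}} X_i^{(r)} X_j^{(s)} X_i^{(t)} \Gamma^{abc}_{rst}. \label{triangle}
    \end{gather}
    If $a,b,c \le n$, these identities follow from \eqref{parity} and \eqref{cubicX} over $\A[1/[2n]!]$.
\end{lem}

\begin{proof}
    The element $X^{(k)}$ equals $X^k/[k]_p!$ plus lower powers of $X$ with coefficients in $\cZ$. This gives \eqref{bigon}.

    Each term on the right of \eqref{cubicX} has smaller total degree than the left side, and no larger degree in either generator. Also, $\cZ X_i = X_i \cZ$. By induction on total degree, it therefore suffices to consider the algebra generated by $x=X_i$ and $y=X_j$ in which the left sides of \eqref{cubicX} vanish. We must show that its component of bidegree $(b,s)$ is spanned by the $x^r y^s x^{b-r}$ with $r \le \min(b,s)$.

    Put $z = xy-pyx$. The relations become $xz=p^{-1}zx$ and $zy=p^{-1}yz$, so this component is spanned by the $y^{s-l}z^l x^{b-l}$ with $l \le \min(b,s)$. Since $xy^s = p^s y^s x + [s]_p y^{s-1}z$, we have
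    \[
        x^r y^s x^{b-r} = [s]_p [s-1]_p \dotsm [s-r+1]_p\, y^{s-r} z^r x^{b-r} + (\text{terms with } l<r).
    \]
    The claim follows. When $a,b,c \le n$, we have divided only by $[1],\dotsc,[2n]$.
\end{proof}

We will see in Proposition~\ref{integral} that the coefficients $\gamma$ and $\Gamma$ are unique and lie in $\cZ_\A$. They depend on the type but not on $n$. For example, the case $a=b=c=1$ of \eqref{triangle} is
\[
    X_jX_iX_j = X_j^{(2)}X_i + X_iX_j^{(2)} +
    \begin{cases}
        (v+v^{-1})X_j^{(2)} + X_j & (B), \\
        0 & (D).
    \end{cases}
\]
In type $B$, this is the devil's Serre relation of \cite{BER24}. For higher relations among idivided powers, see \cite{CLW21}.

\subsection{Definition of the category}

Suppose that an object $\Sgo$ of a strict monoidal category has morphisms $\cu \colon \one \to \Sgo \otimes \Sgo$ and $\ca \colon \Sgo \otimes \Sgo \to \one$ with
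\begin{equation} \label{zigzag}
    (1 \otimes \ca)(\cu \otimes 1) = 1_\Sgo = (\ca \otimes 1)(1 \otimes \cu).
\end{equation}
For $f \in \End(\Sgo^{\otimes 2})$, we write $f_j$ for $f$ acting on strands $j$ and $j+1$. Similarly, $\cu_j$ creates these strands and $\ca_j$ removes them. The quarter turn
\[
    \rot(f) = (1 \otimes 1 \otimes \ca)(1 \otimes f \otimes 1)(\cu \otimes 1 \otimes 1)
\]
is a bijection of $\End(\Sgo^{\otimes 2})$, and
\begin{equation} \label{slide}
    \rot(f)_j \cu_{j+1} = f_{j+1} \cu_j,\qquad \rot(1) = \cu\ca.
\end{equation}
Let $\xi_k$ be the value of $X^{(k)}$ at $B=\beta_n$, taking $P^n=1$ in type $D$. We will see in the proof of Theorem~\ref{functor} that $\xi_k \in \A$.

\begin{defin} \label{Wdef}
    The \emph{spinor web category} $\cW(N)$ is the strict $\kk$-linear monoidal category with one generating object $\Sgo$ and generating morphisms
    \[
        \cu,\qquad \ca,\qquad X^{(1)},\dotsc,X^{(n)} \in \End(\Sgo^{\otimes 2}),
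    \]
    together with $\chi_0,\chi_1 \in \End(\Sgo)$ in type $D$. We set $X^{(0)}=1$, and $X^{(k)}=0$ unless $0 \le k \le n$. In type $D$, we read the subscripts of $\chi$ modulo two and set
    \[
        P^\eta = \chi_0 \otimes \chi_\eta + \chi_1 \otimes \chi_{\eta+1},\qquad
        G^{(k)} = X^{(k)} P^{k+1},\qquad H^{(k)} = X^{(k)} P^k.
    \]
    The relations, for $0 \le a,b,c,k \le n$, are \eqref{zigzag}, relation \eqref{bigon} on two strands, relation \eqref{triangle} on three strands, and
    \begin{equation} \label{curl}
        X^{(k)} \cu = \xi_k \cu,\qquad \ca X^{(k)} = \xi_k \ca.
    \end{equation}
    In type $B$, we also impose
    \begin{equation} \label{relB}
        \ca\cu = d_n,\qquad \rot(X^{(k)}) = X^{(n-k)}.
    \end{equation}
    In type $D$, we require $\chi_0,\chi_1$ to be orthogonal idempotents with sum $1_\Sgo$, and we impose
    \begin{gather}
        X^{(k)} (\chi_\eta \otimes \chi_{\eta'}) = (\chi_{\eta+k} \otimes \chi_{\eta'+k}) X^{(k)},\qquad P^n \cu = \cu,\qquad \ca P^n = \ca, \label{relD1} \\
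        \ca (\chi_\eta \otimes 1) \cu = d_n,\qquad \rot(G^{(k)}) = G^{(n-1-k)},\qquad \rot(H^{(k)}) = H^{(n-k)}. \label{relD2}
    \end{gather}
\end{defin}

Note that \eqref{relD2} forces $X^{(n)} P^{n+1} = 0$.

\section{The staircase webs}

We now find a spanning set for the morphism spaces. We will use the argument again in Section~\ref{sec:kernel}, so we state its hypotheses separately.

Let $\cC$ be a strict $\kk$-linear monoidal category with objects $\Sgo^{\otimes \ell}$, $\ell \in \N$. Assume that it is generated by morphisms $\cu,\ca$ satisfying \eqref{zigzag}, elements $X^{(k)} \in \End(\Sgo^{\otimes 2})$, $k \in \N$, with $X^{(0)}=1$, and unital subalgebras $Z_1 \subseteq \End(\Sgo)$ and $Z_2 \subseteq \End(\Sgo^{\otimes 2})$ with $Z_1 \otimes Z_1 \subseteq Z_2$. For $\ell \ge 3$, let $Z_\ell \subseteq \End(\Sgo^{\otimes \ell})$ be generated by the $\ell-1$ copies of $Z_2$, and let $Z_0=\kk 1_\one$. Put $R = \sum_k X^{(k)} Z_2$. Our hypotheses are as follows.
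\begin{enumerate}[label=(H\arabic*)]
    \item Each $Z_\ell$ is commutative, and $Z_\ell X_j^{(k)} = X_j^{(k)} Z_\ell$.
    \item We have $RR = R = \rot(R)$.
    \item We have $R\cu = (1 \otimes Z_1)\cu$, $\ca R = \ca(1 \otimes Z_1)$, and $\ca R \cu \subseteq \kk 1_\one$.
    \item For $\{i,j\}=\{1,2\}$, we have $X_j^{(a)} X_i^{(b)} X_j^{(c)} \in \sum_{r \le s \le a+c} \sum_t X_i^{(r)} X_j^{(s)} X_i^{(t)} Z_3$.
\end{enumerate}

Define the \emph{staircase}
\[
    \Delta_m = \{ (j,h) \in \Z^2 : 2 \le h \le j \le 2m-h,\ j \equiv h \bmod 2 \}.
\]
We call $h$ the \emph{level} of the box $(j,h)$, and we write $(j',h') \preceq (j,h)$ if $|j-j'| \le h-h'$. For $\pi \colon \Delta_m \to \N$, let
\[
    X^{(\pi)} = \prod_{(j,h) \in \Delta_m} X_j^{(\pi(j,h))} \in \End(\Sgo^{\otimes 2m}),
\]
where lower levels act first. For $m=4$, this product has the form
\[
    X_4^{(f)}\, X_3^{(d)} X_5^{(e)}\, X_2^{(a)} X_4^{(b)} X_6^{(c)}.
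\]
Incomparable boxes have $|j-j'| \ge 2$, so every linear extension of $\preceq$ gives the same product. We call $\pi$ a \emph{plane partition} if $\pi(j,h) \le \pi(j \pm 1,h-1)$ whenever $h \ge 3$.

\begin{prop} \label{span}
    Assume \textup{(H1)--(H4)}. Then $\Hom_\cC(\one,\Sgo^{\otimes \ell})=0$ for odd $\ell$, and
    \[
        \Hom_\cC(\one,\Sgo^{\otimes 2m}) = \sum_{\pi \text{ a plane partition}} X^{(\pi)} Z_{2m} \cu^{\otimes m}.
    \]
\end{prop}

\begin{proof}
    The generators preserve the parity of the number of strands, which proves the first claim. Let $M_m$ be the sum of the $X^{(\pi)} Z_{2m} \cu^{\otimes m}$ over \emph{all} functions $\pi$.

    On $\ell$ strands, put $R_j = \sum_k X_j^{(k)} Z_\ell$. By (H1), (H2), (H4), and \eqref{slide}, we have
    \begin{equation} \label{hecke}
        R_jR_j = R_j,\qquad R_jR_{j+1}R_j = R_{j+1}R_jR_{j+1},\qquad R_j \cu_{j+1} = R_{j+1} \cu_j,
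    \end{equation}
    and $R_iR_j=R_jR_i$ for $|i-j| \ge 2$. Removing the right or left edge of the staircase gives, for $m \ge 2$,
    \begin{equation} \label{peel}
        M_m = R_m R_{m+1} \dotsm R_{2m-2} (M_{m-1} \otimes \cu) = R_m R_{m-1} \dotsm R_2 (\cu \otimes M_{m-1}).
    \end{equation}

    \emph{Step 1: $R_j M_m \subseteq M_m$ for all $j$.} We use induction on $m$, the case $m=1$ being (H3). Let $m \ge 2$ and $j \ge m$, and use the first expression in \eqref{peel}. The case $j=m$ is clear. For $m < j \le 2m-2$, we have
    \[
        R_j R_m \dotsm R_{2m-2} = R_m \dotsm R_{2m-2} R_{j-1},
    \]
    and the induction hypothesis applies. The space $R_{2m-1}$ commutes with $R_m,\dotsc,R_{2m-3}$, and
    \[
        R_{2m-1} R_{2m-2} \cu_{2m-1} = R_{2m-1} R_{2m-1} \cu_{2m-2} = R_{2m-2} \cu_{2m-1}.
    \]
    For $j<m$, the mirror argument applies to the second expression in \eqref{peel}.

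    \emph{Step 2: $M_m = \Hom_\cC(\one,\Sgo^{\otimes 2m})$.} Since $1_\one \in M_0$, it remains to show that the family $(M_m)$ is closed under cups and caps. We have $\cu\ca \in R$ and
    \[
        \cu_j = (\cu\ca)_j \cu_{j+1},\qquad \ca_j = \ca_{j+1} (\cu\ca)_j.
    \]
    By Step 1, only the rightmost cup and cap need to be considered. Clearly $M_{m-1} \otimes \cu \subseteq M_m$, and $\ca M_1 \subseteq M_0$ by (H3).

    Let $m \ge 2$. By \eqref{peel}, (H1), and (H3), the space $M_m$ is spanned by elements
    \[
        Y f_{2m-2} \big( w \otimes (1 \otimes z)\cu \big),\qquad f \in R,\ z \in Z_1,\ w \in M_{m-1},
    \]
    where $Y$ is a product of elements $X_j^{(k)}$ with $j \le 2m-3$. By \eqref{slide}, such an element equals $Y g_{2m-1} \cu_{2m-2} w$ with $g = (1 \otimes z)\rot^{-1}(f) \in R$. Write $\ca g = \ca(1 \otimes z')$ with $z' \in Z_1$. Applying $\ca_{2m-1}$ then gives $Y(1^{\otimes (2m-3)} \otimes z')w$, which lies in $M_{m-1}$ by Step 1.

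    \emph{Step 3: straightening.} Order the functions $\pi$ lexicographically, reading higher levels first. This is a well-order. Suppose that $\pi$ is not a plane partition. By left--right symmetry, we may assume that
    \[
        b := \pi(j,h) > c := \pi(j-1,h-1)
    \]
    for some box with $h \ge 3$. Let $\Delta'$ be the set of boxes $\preceq (j+1,h-1)$. It is a translate of $\Delta_{h-1}$, standing on the $h-1$ cups that create strands $j-h+3,\dotsc,j+h$. These strands include $j$ and $j+1$. The other boxes $\preceq (j,h)$ are the $(j-l,h-l)$ with $0 \le l \le h-2$. Hence
    \[
        X^{(\pi)} = Y_3\, X_j^{(b)} X_{j-1}^{(c)}\, Y_2 Y_1,
    \]
    where $Y_1$ is the product over $\Delta'$, $Y_2$ is the product over the $(j-l,h-l)$ with $l \ge 2$, and $Y_3$ is the product over the remaining boxes. By (H4) with $a=0$,
    \[
        X_j^{(b)} X_{j-1}^{(c)} \in \sum_{r \le s \le c} \sum_t X_j^{(r)} X_{j-1}^{(s)} X_j^{(t)} Z_{2m}.
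    \]
    By (H1), the algebra $Z_{2m}$ can be moved freely through these products. The factor $X_j^{(t)}$ commutes with $Y_2$. By Step 1 for $M_{h-1}$, it can then be absorbed into $Y_1 \cu^{\otimes m}$ at the cost of changing the labels on $\Delta'$.

    Thus $X^{(\pi)} Z_{2m} \cu^{\otimes m}$ lies in a sum of spaces $X^{(\pi')} Z_{2m} \cu^{\otimes m}$, where $\pi'$ agrees with $\pi$ on all levels $\ge h$, except that $\pi'(j,h) = r \le c < b$. Each such $\pi'$ is smaller than $\pi$, and induction completes the proof.
\end{proof}

We return to $\cW(N)$. In type $B$, let $\Pi_m$ be the set of plane partitions on $\Delta_m$ with entries at most $n$, and put $w_\pi = X^{(\pi)} \cu^{\otimes m}$. In type $D$, let $\Pi_m$ be the set of pairs $(\pi,\eta)$, where $\pi$ is such a plane partition and $\eta \in (\Z/2\Z)^m$ satisfies $\eta_l = \eta_{l+1}$ whenever $\pi(2l,2)=n$. Put
\[
    w_{\pi,\eta} = X^{(\pi)} \big( (\chi_{\eta_1} \otimes 1)\cu \otimes \dotsb \otimes (\chi_{\eta_m} \otimes 1)\cu \big).
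\]
We call the morphisms indexed by $\Pi_m$ the \emph{staircase webs}.

\begin{cor} \label{webspan}
    The staircase webs span $\Hom_{\cW(N)}(\one,\Sgo^{\otimes 2m})$.
\end{cor}

\begin{proof}
    Let $Z_1 = \kk 1_\Sgo$ in type $B$ and $Z_1 = \kk\chi_0 + \kk\chi_1$ in type $D$, and let $Z_2 = Z_1 \otimes Z_1$. By \eqref{relD1}, the morphism $\chi_\eta$ becomes $\chi_{\eta+n}$ on sliding around a cup or cap. Hypotheses (H1)--(H4) now follow directly from Definition~\ref{Wdef}, so Proposition~\ref{span} applies. Labels greater than $n$ give zero. In type $D$, strands $2l$ and $2l+1$ leave the cups carrying $\chi_{\eta_l+n} \otimes \chi_{\eta_{l+1}}$. Since $X^{(n)}P^{n+1}=0$, this is killed by $X^{(n)}$ unless $\eta_l=\eta_{l+1}$.
\end{proof}

\section{The spin module}

In this section we compute the action of the divided powers on two copies of the spin module. We follow the conventions of \cite[\S4]{MS25}. The vectors $\epsilon_1,\dotsc,\epsilon_n$ are orthonormal. The simple roots are $\alpha_i = \epsilon_i - \epsilon_{i-1}$ for $i \ge 2$, together with $\alpha_1=\epsilon_1$ in type $B$ and $\alpha_1 = \epsilon_1+\epsilon_2$ in type $D$. The element $k_i$ acts on weight $\nu$ by $q^{(\alpha_i,\nu)}$, and
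\[
    \Delta(e_i) = e_i \otimes k_i + 1 \otimes e_i,\qquad \Delta(f_i) = f_i \otimes 1 + k_i^{-1} \otimes f_i.
\]
Let $U_\kk(\fso(N))\md$ be the category of weight modules, finitely generated over $\kk$, for Lusztig's divided power form \cite{Lus10}. Its morphisms preserve weights and commute with all $e_i^{(k)}$ and $f_i^{(k)}$.

The \emph{spin module} $S$ has basis $x_\nu$, $\nu \in \{\pm\frac12\}^n$, with $e_i x_\nu = x_{\nu+\alpha_i}$ and $f_i x_\nu = x_{\nu-\alpha_i}$. Here a vector is zero if its index is not in $\{\pm\frac12\}^n$, and the higher divided powers act as zero; see \cite[\S5A.1]{Jan96}. In type $D$, we have $S = S_0 \oplus S_1$, where the half-spin module $S_\eta$ is spanned by the $x_\nu$ whose number of negative coordinates has parity $\eta$.

A basis vector of $S^{\otimes \ell}$ is recorded by an $n \times \ell$ matrix of signs, which we call a \emph{state}. The columns correspond to the tensor factors. We write $\boxtimes$ for the tensor product over the rows. A row is \emph{mixed} at position $j$ if its entries in columns $j$ and $j+1$ differ, and to \emph{flip} it is to exchange these two different entries.

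\subsection{Wenzl's operator}

For the rest of this section we work over $\K$. On a single row of length two, let $E_0$, $E_+$, and $E_-$ be the projections onto the spans of $\{{+}{+},{-}{-}\}$, $\{{+}{-}\}$, and $\{{-}{+}\}$, respectively. Let $J$ flip a mixed row and kill the others, and let $K = E_0 + pE_+ + p^{-1}E_-$. We define an operator $B$ on $S \otimes S$ by induction on the number of rows:
\begin{equation} \label{Bdef}
    B = \beta_0 \quad (n=0),\qquad B = B \boxtimes K + 1 \boxtimes J \quad (n \ge 1).
\end{equation}
In formulas of this kind, operators to the left of $\boxtimes$ act on the first $n-1$ rows. In type $D$, let $\chi_\eta$ be the projection onto $S_\eta$. Then $P^\eta$ projects onto the states whose number of mixed rows has parity $\eta$.

\begin{prop}[{cf.\ \cite{Wen20}}] \label{wenzl}
    The operator $B$ is a module endomorphism of $S \otimes S$. The operators $B_i$ and $P_i^\eta$ define an action of $\bU$ on $S^{\otimes 3}$.
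\end{prop}

Our conventions differ from Wenzl's, so we give a proof in Appendix~\ref{app}.

\subsection{Integrality}

\begin{lem} \label{recursion}
    Let $k \in \Z$ and $n \ge 1$. In type $B$,
    \[
        X^{(k)} = X^{(k)} \boxtimes E_0 + X^{(k-1)} \boxtimes J + \sum_\pm \big( p^{\pm k} X^{(k)} + \theta_k^{\pm 1} X^{(k-1)} \big) \boxtimes E_\pm.
    \]
    In type $D$,
    \begin{align*}
        G^{(k)} &= G^{(k)} \boxtimes E_0 + G^{(k-1)} \boxtimes J + \sum_\pm p^{\pm k} H^{(k)} \boxtimes E_\pm, \\
        H^{(k)} &= H^{(k)} \boxtimes E_0 + H^{(k-1)} \boxtimes J + \sum_\pm \big( p^{\pm k} G^{(k)} + \theta_k^{\pm 1} G^{(k-2)} \big) \boxtimes E_\pm.
    \end{align*}
    For $n=0$, we have $X^{(k)} = \delta_{k,0}$ and, in type $D$, $G^{(k)}=0$.
\end{lem}

\begin{proof}
    The case $n=0$ is immediate. If the last row is not mixed, then $B$ acts as it does on the first $n-1$ rows. If it is mixed, then $B$ acts by
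    \[
        M = \begin{pmatrix} pz & 1 \\ 1 & p^{-1}z \end{pmatrix},
    \]
    where $z$ is the operator $B$ on the first $n-1$ rows, and $P^\eta$ acts as $P^{\eta+1}$ on those rows. It therefore suffices to prove that the following matrices have the stated entries:
    \[
        \begin{array}{c|cc}
            & \text{diagonal entries} & \text{both other entries} \\ \hline
            \varphi_k(M) & p^{\pm k}\varphi_k + \theta_k^{\pm 1}\varphi_{k-1} & \varphi_{k-1} \\
            g_k(M) & p^{\pm k} h_k & g_{k-1} \\
            h_k(M) & p^{\pm k} g_k + \theta_k^{\pm 1} g_{k-2} & h_{k-1}
        \end{array}
    \]
    Here the upper sign gives the first diagonal entry. We use induction on $k$, the cases $k \le 0$ being clear. By the symmetry $v \mapsto v^{-1}$, it is enough to check the first row of each matrix. We use repeatedly that $p^{\mp 1}[k]_p + p^{\pm k} = [k+1]_p$.

    In type $B$, we have $z\varphi_k = [k+1]_p \varphi_{k+1} + \beta_k \varphi_k$. The first row of $\varphi_k(M)(M-\beta_k)$ therefore has entries
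    \begin{gather*}
        p^{k+1}[k+1]_p \varphi_{k+1} + \big( p^k(p-1)\beta_k + \theta_{k+1}[k]_p \big)\varphi_k + \big( \theta_k(p\beta_{k-1}-\beta_k) + 1 \big) \varphi_{k-1}, \\
        [k+1]_p \varphi_k + (\theta_k + p^{-1}\beta_{k-1} - \beta_k) \varphi_{k-1}.
    \end{gather*}
    Both coefficients of $\varphi_{k-1}$ vanish by \eqref{beta}. Since $(p-1)\beta_k = -v([k+1]_p - [k]_p)$, the coefficient of $\varphi_k$ in the first entry is $\theta_{k+1}[k+1]_p$, as required.

    In type $D$, we have
    \[
        z g_k = [k+1]_p h_{k+1},\qquad z h_k = [k+1]_p g_{k+1} + [k]_p g_{k-1}.
    \]
    The first row of $M g_k(M)$ has entries
    \begin{gather*}
        p^{k+1} z h_k + g_{k-1} = [k+1]_p (p^{k+1} g_{k+1} + p^k g_{k-1}), \\
        pz g_{k-1} + p^{-k} h_k = [k+1]_p h_k.
    \end{gather*}
    The first row of $M h_k(M) - [k]_p g_{k-1}(M)$ has entries
    \begin{gather*}
        p^{k+1} z g_k + p^k z g_{k-2} + (1 - p^{k-1}[k]_p) h_{k-1} = p^{k+1}[k+1]_p h_{k+1}, \\
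        pz h_{k-1} + p^{-k} g_k + (p^{1-k} - [k]_p) g_{k-2} = [k+1]_p g_k.
    \end{gather*}
    Dividing by $[k+1]_p$ gives the formulas for $h_{k+1}(M)$ and $g_{k+1}(M)$.
\end{proof}

\begin{cor} \label{flips}
    The matrix entries of $X^{(k)}$ lie in $\A$. An entry is zero unless the two states differ by flipping at most $k$ rows. If they differ by flipping exactly $k$ rows, the entry is a power of $p$.
\end{cor}

\begin{proof}
    This follows from Lemma~\ref{recursion} by induction on $n$. When exactly $k$ rows are flipped, the terms containing $\theta_k^{\pm 1}$ do not contribute.
\end{proof}

\begin{prop} \label{integral}
    The coefficients in \eqref{bigon} and \eqref{triangle} are unique and lie in $\cZ_\A$.
\end{prop}

\begin{proof}
    By symmetry, we may take $(i,j)=(1,2)$. Both right sides are combinations of monomials $X_1^{(r)} X_2^{(s)} X_1^{(t)}$ with $r \le s$. Fix parities $\eta,\eta'$, and let $\bU$ act on $S^{\otimes 3}$ with $n$ large. To each triple $(r,s,t)$ that occurs, attach a matrix entry in which
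    \begin{itemize}
        \item $r$ rows change from ${+}{+}{-}$ to ${-}{+}{+}$,
        \item $s-r$ rows change from ${+}{+}{-}$ to ${+}{-}{+}$,
        \item $t$ rows change from ${+}{-}{-}$ to ${-}{+}{-}$,
    \end{itemize}
    and the other rows do not change. In type $D$, choose the other rows so that the source state is fixed by $P_1^\eta P_2^{\eta'}$.

    Consider this entry of $X_1^{(r')} X_2^{(s')} X_1^{(t')}$. Rows of the first kind must be flipped by the middle and left factors, those of the second kind by the middle factor, and those of the third kind by an outer factor. By Corollary~\ref{flips}, the entry is zero unless $r' \ge r$, $s' \ge s$, and $r'+t' \ge r+t$. If the two triples are equal, all flips are forced and the entry is a power of $p$.

    Thus the coefficients (in type $D$, their components on $P_1^\eta P_2^{\eta'}$) solve a triangular system over $\A$ with units on the diagonal. Its constant terms are entries of the left side of \eqref{bigon} or \eqref{triangle}, and these lie in $\A$.
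\end{proof}

\section{The incarnation functor}

In this section $\kk$ is again an arbitrary commutative $\A$-algebra. We define $\cu \colon \kk \to S \otimes S$ and $\ca \colon S \otimes S \to \kk$ as products over the rows. On row $i$,
\[
    \cu = \theta_i ({+}{-}) + ({-}{+}),\qquad \ca({+}{-}) = 1,\qquad \ca({-}{+}) = \theta_i^{-1},
\]
and $\ca$ kills ${+}{+}$ and ${-}{-}$.

\begin{theo} \label{functor}
    There is a $\kk$-linear monoidal functor $\bI \colon \cW(N) \to U_\kk(\fso(N))\md$ sending $\Sgo$ to $S$ and each generating morphism to the operator of the same name.
\end{theo}

\begin{proof}
    All the operators are defined over $\A$, so we may check the claim over $\K$. Relation \eqref{zigzag} holds row by row. Relations \eqref{bigon} and \eqref{triangle} hold by Proposition~\ref{wenzl}, once we know that $X^{(k)}=0$ for $k>n$.

    The quarter turn is computed row by row. On row $n$, we have
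    \[
        \rot(E_0) = J,\qquad \rot(J) = E_0,\qquad \rot(E_\mp) = \theta_n^{\pm 1} E_\pm.
    \]
    We prove the rotation formulas in \eqref{relB} and \eqref{relD2} for all $k \in \Z$ by induction on $n$. They are clear for $n=0$. Apply $\rot$ to Lemma~\ref{recursion}. The terms in $E_0$ and $J$ are exchanged as required. Since $\theta_n p^{-k} = \theta_{n-k}$ and $\theta_n\theta_k^{-1} = p^{n-k}$, the coefficient of $E_\pm$ is
    \begin{align*}
        &p^{\pm(n-k)} X^{(n-k)} + \theta_{n-k}^{\pm 1} X^{(n-k-1)} && \text{in } \rot(X^{(k)}) \text{ (type $B$)}, \\
        &p^{\pm(n-1-k)} H^{(n-1-k)} && \text{in } \rot(G^{(k)}), \\
        &p^{\pm(n-k)} G^{(n-k)} + \theta_{n-k}^{\pm 1} G^{(n-k-2)} && \text{in } \rot(H^{(k)}).
    \end{align*}
    These agree with Lemma~\ref{recursion}, which completes the induction. In particular, $X^{(k)}=0$ for $k>n$.

    By \eqref{beta}, the vector $(\theta_n,1)$ is an eigenvector of the symmetric matrix $M$ at $z=\beta_{n-1}$, with eigenvalue $\beta_n$. By induction, $B\cu = \beta_n\cu$ and $\ca B = \beta_n \ca$. Every row of $\cu$ and $\ca$ is mixed, so \eqref{curl} and the last two relations in \eqref{relD1} follow. As $\cu$ has a coordinate equal to $1$, we also get $\xi_k \in \A$. The first relation in \eqref{relD1} holds because $g_k$ and $h_k$ are polynomials of parity $k$. Finally, $\ca\cu = \prod_{i=1}^n (\theta_i+\theta_i^{-1})$. In type $D$ we have $\theta_1=1$, so $\chi_0$ and $\chi_1$ each contribute half of this product.

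    The operators $X^{(k)}$ and $\chi_\eta$ are module maps, and hence so is $\rot(1) = \cu\ca$. Its image is a one-dimensional submodule of weight zero, which is trivial. Therefore $\cu$ and $\ca$ are module maps.
\end{proof}

To study $\bI$, we view a state of $S^{\otimes \ell}$ as a tuple $\mu = (\mu_1,\dotsc,\mu_n)$ of paths, where $\mu_i(j)$ is the sum of the first $j$ signs in row $i$. Flipping row $i$ at position $j$ changes $\mu_i(j)$ by $\pm 2$ and changes no other value. We call $\mu$ \emph{dominant} if the weight of its first $j$ columns is dominant for every $j$. This means that
\[
    \mu_n(j) \ge \dotsb \ge \mu_2(j) \ge |\mu_1(j)|,\qquad \text{and } \mu_1(j) \ge 0 \text{ in type } B.
\]

For a dominant state $\mu$ of $S^{\otimes 2m}$ of weight zero, put
\[
    \pi_\mu(j,h) = \#\{ i : |\mu_i(j)| \ge h \},\qquad (j,h) \in \Delta_m.
\]
In type $D$, also put $\eta_l = 0$ if $\mu_1(2l-1)>0$ and $\eta_l=1$ otherwise. This defines a bijection from the dominant states of weight zero to $\Pi_m$. Indeed, the $|\mu_i|$ are nested Dyck paths. They correspond to a chain of $n$ lower sets in $\Delta_m$, and hence to a plane partition with entries at most $n$. In type $D$, the sign of $\mu_1$ can change between $2l-1$ and $2l+1$ exactly when $\mu_1(2l)=0$, that is, when $\pi_\mu(2l,2)<n$.

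\begin{lem} \label{triangular}
    The square matrix that records the coefficients of the dominant states in the images of the staircase webs is invertible.
\end{lem}

\begin{proof}
    Consider a staircase web with plane partition $\pi$. The coefficient of a dominant state $\mu$ in its image is a sum over \emph{histories}. A history consists of an initial state occurring in the cups and, for each box $(j,h)$, a set of at most $\pi(j,h)$ rows that are flipped at position $j$.

    In the initial state, all path values have absolute value at most $1$. Level $h$ changes only the positions $j \equiv h \bmod 2$, and neighbouring values differ by $1$. By induction, all absolute values are at most $h$ after level $h$. By parity, those at positions $j \equiv h$ are at most $h-2$ before level $h$. Hence, for $(j,h) \in \Delta_m$, the number of times that row $i$ is flipped at position $j$ on levels $\ge h$ is at least
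    \begin{equation} \label{need}
        \#\{ h' \ge h : h' \equiv j \bmod 2,\ h' \le |\mu_i(j)| \}.
    \end{equation}
    Summing over $i$, we see that the coefficient is zero unless
    \[
        \sum_{h' \ge h} \pi_\mu(j,h') \le \sum_{h' \ge h} \pi(j,h') \qquad \text{for all } (j,h) \in \Delta_m.
    \]
    These inequalities define a partial order on plane partitions.

    Suppose that $\pi_\mu = \pi$. Then every bound \eqref{need} is attained. So the box $(j,h)$ flips exactly the $\pi(j,h)$ rows with $|\mu_i(j)| \ge h$, and every flip moves a value away from zero. There is exactly one such sequence of states ending at $\mu$. Its state after level $h$ is obtained from $\mu$ by keeping the signs and truncating $|\mu_i(j)|$ at $h$ or $h-1$, whichever has the parity of $j$. In its initial state, column $2l-1$ has the sign of $\mu_1(2l-1)$ in the first row and $+$ in all other rows. In type $D$, this state therefore occurs in the cups if and only if the web and $\mu$ have the same $\eta$.

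    The contribution of this history is a unit, by Corollary~\ref{flips} and the definition of $\cu$. The matrix is thus triangular with units on the diagonal.
\end{proof}

\begin{lem} \label{detect}
    Let $w \in S^{\otimes \ell}$ be a nonzero weight vector that is killed by all $e_i^{(k)}$ with $k \ge 1$. Then some dominant state has a nonzero coefficient in $w$.
\end{lem}

\begin{proof}
    We first show that the weight $\lambda$ of $w$ is dominant. Suppose that $\langle \lambda,\alpha_i^\vee \rangle = -d<0$. For all large $k$, the commutation formula for divided powers gives
    \[
        0 = e_i^{(k)} f_i^{(k)} w = \qbinom{-d}{k}_i w = (-1)^k \qbinom{k+d-1}{d-1}_i w.
    \]
    If $a \ge 1$ and $\qbinom{L}{a}_i w=0$ for all large $L$, then the quantum Pascal identity gives $\qbinom{L}{a-1}_i w = 0$ for all large $L$. Descending to $a=0$, we get $w=0$, a contradiction.

    Now use induction on $\ell$. Write $w = \sum_\nu w_\nu \otimes x_\nu$, and choose $\nu$ minimal in the dominance order with $w_\nu \ne 0$. Since $w_{\nu-\alpha_i}=0$, the coefficient of $x_\nu$ in $e_i^{(k)}w$ is a unit multiple of $e_i^{(k)} w_\nu$. So the induction hypothesis applies to $w_\nu$ and yields a dominant state. Appending the column $\nu$ keeps it dominant, because $\lambda$ is dominant.
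\end{proof}

\begin{theo} \label{main}
    For every $N \ge 3$ and every commutative $\Z[q^{\pm 1/2}]$-algebra $\kk$, the functor $\bI$ is full and faithful. The staircase webs form a $\kk$-basis of $\Hom_{\cW(N)}(\one,\Sgo^{\otimes 2m})$.
\end{theo}

\begin{proof}
    By \eqref{zigzag}, it suffices to consider morphisms from $\one$ to $\Sgo^{\otimes \ell}$. For odd $\ell$, both morphism spaces vanish. Let $\ell=2m$. The staircase webs span by Corollary~\ref{webspan}, and their images are linearly independent by Lemma~\ref{triangular}. Hence they form a basis and $\bI$ is faithful.

    Let $w \in S^{\otimes 2m}$ be invariant. By Lemma~\ref{triangular}, we can subtract from $w$ a combination of images of staircase webs so that every dominant state has coefficient zero. The difference is zero by Lemma~\ref{detect}. Hence $\bI$ is full.
\end{proof}

\begin{cor} \label{simple}
    Suppose that $[2n]!$ is invertible in $\kk$. Then $\cW(N)$ is generated by $\cu$, $\ca$, $X$, and, in type $D$, the $\chi_\eta$. If the $X^{(k)}$ are defined as polynomials in $X$ by \eqref{dpB} and \eqref{dpD}, then relations \eqref{bigon} and \eqref{triangle} may be replaced by \eqref{cubicX} and $X^{(n+1)}=0$.
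\end{cor}

\begin{proof}
    The polynomial formulas and the new relations hold for the operators, so they hold in $\cW(N)$ by Theorem~\ref{main}. Conversely, the new presentation implies that $X^{(k)}=0$ for $n<k \le 2n$. In type $B$, this is because $\varphi_{n+1}$ divides $\varphi_k$. In type $D$, it is because $G^{(n)}=G^{(n+1)}=0$ and $g_k$ divides both $g_{k+2}$ and $h_{k+1}$. Relations \eqref{bigon} and \eqref{triangle} then follow from the last statement of Lemma~\ref{constants}.
\end{proof}

\section{Essential surjectivity of the incarnation functor}

In this section $\kk$ is a field. A module is \emph{tilting} if it has both a Weyl filtration and a dual Weyl filtration. We use two standard facts. First, tilting modules are closed under tensor products and direct summands; see \cite{Par94} and \cite[Ch.~27]{Lus10}. Second, the indecomposable ones are the $T(\lambda)$ for $\lambda$ dominant, where the weights of $T(\lambda)$ are at most $\lambda$ and the weight $\lambda$ occurs once; see \cite{Rin91,And92,Dot03}. The spin and half-spin modules are minuscule, and hence tilting.

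For $1 \le k \le n$, let $\lambda_k = \epsilon_{k+1} + \dotsb + \epsilon_n$. Apart from the spin weights, the fundamental weights are the $\lambda_k$ with $1 \le k<n$ in type $B$, and with $2 \le k<n$ in type $D$. Let $u_k \in S \otimes S$ be the vector that is $\cu$ on the first $k$ rows and ${+}{+}$ on the others. It has weight $\lambda_k$. By Lemma~\ref{recursion}, rows that are not mixed can be ignored when applying $X^{(k)}$. The proof of Theorem~\ref{functor}, applied to $k$ or fewer rows, therefore shows that
\begin{equation} \label{uk}
    X^{(k)} u_k = d_k u_k,\qquad \text{and $X^{(k)}$ kills states with fewer than $k$ mixed rows.}
\end{equation}
For the eigenvalue, note that on $k$ rows $X^{(k)}$ equals $\rot(1)$ in type $B$ and $\rot(P^0)$ in type $D$.

\begin{theo} \label{tilt}
    The functor $\bI$ induces an equivalence from the additive Karoubi envelope $\Kar(\cW(N))$ to the category of tilting modules if and only if \eqref{range} holds.
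\end{theo}

\begin{proof}
    Condition \eqref{range} says that $d_{n-1} \ne 0$. By Theorem~\ref{main}, we must decide when every $T(\lambda)$ is a summand of a tensor power of $S$.

    Suppose that $d_{n-1} \ne 0$, and let $1 \le k<n$. Then $d_k \ne 0$. By Fitting's lemma, the image of a high power of $X^{(k)}$ is a summand of $S \otimes S$. By \eqref{uk}, it contains $u_k$, and each of its weights has at least $k$ coordinates equal to zero. The dominant weight $\lambda_k$ thus has the greatest length among its weights, and so is maximal. Hence $T(\lambda_k)$ is a summand of $S \otimes S$. We now have $T(\lambda)$ for every fundamental weight $\lambda$, and all other $T(\lambda)$ are summands of tensor products of these.

    Suppose instead that $d_{n-1}=0$, which forces $N \ge 5$. Restrict to the subalgebra for $\fso(N-2)$ given by the indices $1,\dotsc,n-1$. The module $S$ becomes two copies of the spin module $S'$. The highest weight line of $T(\epsilon_n)$ becomes a trivial summand, since no other weight has last coordinate $1$. If $T(\epsilon_n)$ were a summand of a tensor power of $S$, the trivial module would therefore be a summand of $S' \otimes M$ for some module $M$. By duality, every composite $\kk \to S' \otimes M \to \kk$ has the form $\ca(1 \otimes z)\cu$ with $z \in \End(S')$. Such a $z$ is a scalar in type $B$ and a combination of $\chi_0,\chi_1$ in type $D$. The composite is thus a multiple of $d_{n-1}=0$, a contradiction.
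\end{proof}

Now suppose that $\kk \supseteq \K$, so that Corollary~\ref{simple} applies. For $1 \le k \le n$, let
\[
    Q_k = \prod_{y \ne k} \frac{B-\beta_y}{\beta_k-\beta_y},\qquad B = X + \beta_0,
\]
where $0 \le y \le n$ in type $B$ and $-n \le y \le n$ in type $D$. To \emph{split} an idempotent $Q \in \End(\Sgo^{\otimes \ell})$ is to adjoin a generating object $\mathsf{L}$ and generating morphisms $\iota \colon \mathsf{L} \to \Sgo^{\otimes \ell}$ and $\varpi \colon \Sgo^{\otimes \ell} \to \mathsf{L}$, with relations $\varpi\iota=1$ and $\iota\varpi=Q$.

\begin{cor} \label{spider}
    Suppose that $\kk \supseteq \K$. In the presentation of Corollary~\ref{simple}, split $Q_k$ for each fundamental weight $\lambda_k$, and in type $D$ also split $\chi_0$ and $\chi_1$. The result is a presentation of the full monoidal subcategory of $U_\kk(\fso(N))\md$ generated by $S$ and the fundamental modules.
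\end{cor}

\begin{proof}
    We have $Bu_k = \beta_k u_k$. By \eqref{quad} and \eqref{Bdef}, the eigenvalues of $B$ on states with $l$ mixed rows lie among the $\beta_y$ with $|y| \le l$. So $\lambda_k$ is a maximal weight of the $\beta_k$-eigenspace, which therefore contains the simple module $L(\lambda_k)$. In type $D$, so does the $\beta_{-k}$-eigenspace, because $(\chi_0-\chi_1) \otimes 1$ anticommutes with $B$. The $\beta_0$-eigenspace contains the submodule generated by the states with no mixed row. By the classical decomposition of $S \otimes S$, recalled in \cite[\S4]{MS25}, these submodules exhaust $S \otimes S$. Hence $\bI(Q_k)$ is a projection onto $L(\lambda_k)$. Splitting idempotents produces a full subcategory of the Karoubi envelope, so the claim follows from Theorem~\ref{main}.
\end{proof}

In type $D$, the object $\Sgo$ is now the direct sum of two new objects. Writing each generator and relation in components removes it and leaves exactly the fundamental modules as generating objects.

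\section{The kernel for the quantum spin Brauer category} \label{sec:kernel}

In this final section $\kk = \mathbb{C}(q^{1/4})$, and we write $\{a\} = q^a+q^{-a}$. We first recall what we need from \cite[\S\S2, 3, 6]{MS25}.

The category $\QSB(N)$ is braided and strict pivotal. It is generated by self-dual objects $\Sgo$ and $\Vgo$ and a vertex $\tau \colon \Vgo \otimes \Sgo \to \Sgo$. Curls can be removed at the cost of a scalar, as can a crossing of the $\Vgo$-leg of a vertex with one of its $\Sgo$-legs. An $\Sgo$-circle equals a nonzero scalar $d_\Sgo$, and a $\Vgo$-circle equals $[N-1]+1$. Let $\tau_k \colon \Vgo^{\otimes k} \otimes \Sgo \to \Sgo$ be the $k$-fold iterate of $\tau$. The braiding $T$ of $\Vgo$ with itself satisfies the Kauffman skein relation $T-T^{-1} = (q-q^{-1})(1-\cu_\Vgo\ca_\Vgo)$, and
\begin{equation} \label{clifford}
    \tau_2 \big( (1+qT) \otimes 1 \big) = (q^{2-N}+1)\, \ca_\Vgo \otimes 1,\qquad
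    \tau_2 (\cu_\Vgo \otimes 1) = ([N-1]+1) 1_\Sgo.
\end{equation}
A crossing of $\Vgo$ with $\Sgo$ is a combination of two planar diagrams, each with two vertices on the $\Sgo$-strand.

The quantum antisymmetrizer $A_k \in \End(\Vgo^{\otimes k})$ is an idempotent that is killed by caps, absorbs crossings up to a scalar, and is invariant under a half turn. Put
\[
    Y_k = (\tau_k \otimes 1_\Sgo)(A_k \otimes \cu) \colon \Vgo^{\otimes k} \to \Sgo \otimes \Sgo,
\]
and let $Y_k^*$ be its half turn. It is shown in \cite[\S3]{MS25} that $Y_1^*Y_1 = d_\Sgo 1_\Vgo$. The two trace formulas proved there specialize to
\begin{equation} \label{traces}
    \Tr(A_k) = \frac{\{\frac N2-k\}}{\{\frac N2\}} \qbinom{N}{k},\qquad
    \Tr(Y_k^*Y_k) = d_\Sgo \prod_{i=0}^{k-1} \frac{\{\frac N2-1\}[N-i]}{\{\frac N2-i\}}.
\end{equation}
Earlier computations of quantum Fierz coefficients appear in \cite{Wes10}. Let $N'=n$ if $N$ is odd and $N'=N$ if $N$ is even.

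\begin{theo} \label{kernel}
    For $N \ge 3$, the kernel of $\bF \colon \QSB(N) \to U_q(N)\md$ is the tensor ideal generated by
    \begin{equation} \label{fierz}
        1_{\Sgo \otimes \Sgo} - \sum_{k=0}^{N'} c_k Y_k Y_k^*,\qquad \text{where }
        c_k = \frac{1}{d_\Sgo [k]!} \prod_{i=1}^k \frac{\{\frac N2-i\}}{\{\frac N2-1\}}.
    \end{equation}
\end{theo}

We need one lemma, whose proof adapts the reduction in \cite[Prop.~8.3]{MS25}.

\begin{lem} \label{absorb}
    Let $f \in \End(\Sgo \otimes \Sgo)$ be a positive or negative crossing, or $\rot(Y_lY_l^*)$ for some $l$. Then $fY_k \in \kk Y_k$ for all $k$.
\end{lem}

\begin{proof}
    The diagrams making up $fY_k$ contain a single $\Sgo$-arc and no $\Sgo$-loop. If $f$ is a crossing, we slide it below the vertices by naturality and remove the resulting curl. So we may assume that the arc does not cross itself. We resolve all crossings of $\Vgo$ with $\Sgo$. We then pull the $\Vgo$-strands lying inside the arc over it to the outside, and remove the crossing created next to each of their vertices. After straightening the arc, it suffices to prove that
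    \[
        \tau_l (WA_k \otimes 1) \in \kk\, \tau_k(A_k \otimes 1) \qquad \text{for every tangle } W \colon \Vgo^{\otimes k} \to \Vgo^{\otimes l}.
    \]

    We use induction on $l$. By the Kauffman relations, $W$ is a combination of tangles consisting of a braid, then caps, then cups, then a braid. Hence $WA_k$ is a combination of morphisms $W'(\cu_\Vgo^{\otimes j} \otimes A_k)$, where $W'$ is a braid and $l=k+2j$. By the first relation in \eqref{clifford}, $\tau_l(W' \otimes 1)$ is a multiple of $\tau_l$ plus terms $\tau_{l-2}(W'' \otimes 1)$, and the induction hypothesis handles the latter. If $j=0$, we are done. If $j>0$, the second relation in \eqref{clifford} lowers $l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kernel}]
    The image of $\bF(A_k)$ is the $k$-th quantum exterior power of the natural module. For $0 \le k \le N'$, these are pairwise nonisomorphic simple $U_q(N)$-modules with direct sum $S \otimes S$; see \cite[\S\S4, 6]{MS25}. By Schur's lemma and \eqref{traces}, we have $c_k \bF(Y_k^*Y_k) = \bF(A_k)$. So the $c_k\bF(Y_kY_k^*)$ are the projections onto the simple summands of $S \otimes S$, and $\bF$ kills \eqref{fierz}.

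    Let $\mathcal{Q}$ be the quotient of $\QSB(N)$ by \eqref{fierz}, and let $\cC$ be its full subcategory on the tensor powers of $\Sgo$. Since $\Vgo$ is a retract of $\Sgo \otimes \Sgo$, it suffices to show that $\bF$ is injective on each $\Hom_\cC(\one,\Sgo^{\otimes \ell})$. We will apply Proposition~\ref{span}.

    Let $R$ be the span in $\mathcal{Q}$ of the $Y_kY_k^*$, $0 \le k \le N'$. Any $f$ as in Lemma~\ref{absorb} satisfies $fR \subseteq R$. As $1 \in R$ by \eqref{fierz}, we get $f \in R$. Thus $R$ contains the crossings and $\rot(R) \subseteq R$. Since $R$ is finite dimensional, $\rot(R)=R$, and then $RR=R$. The functor $\bF$ sends our spanning set of $R$ to a basis, so it gives an algebra isomorphism $R \cong \End_{U_q(N)}(S \otimes S)$.

    Put $B = \rot(Y_1Y_1^*)/\{\frac N2-1\}$. Up to this scalar, $B$ is the barbell, in which one $\Vgo$-edge joins two vertical $\Sgo$-strands. It generates $R$ by \cite[Lem.~7.8]{MS25}. The cubic barbell relation at the end of \cite[\S2]{MS25}, together with its half turn, says that $B_1$ and $B_2$ satisfy \eqref{cubic}. Also, $B$ acts on $\cu$ and $\ca$ by a scalar, by \eqref{clifford}.

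    The category $\cC$ is generated by $\cu$, $\ca$, and $R$. To see this, insert $1_\Vgo = d_\Sgo^{-1} Y_1^*Y_1$ and use naturality to replace every crossing that involves $\Vgo$ by crossings of $\Sgo$-strands. Make the same insertion on every closed $\Vgo$-loop. Each $\Vgo$-edge now joins two vertices and crosses nothing, so it is isotopic to a barbell.

    Suppose that $N$ is odd. Take $Z_1=Z_2=\kk$, and let $X^{(k)} = B^k$ for $k \le n$ and $X^{(k)}=0$ for $k>n$. As $\dim R = n+1$, every $X^{(k)}$ is the value at $B$ of a monic polynomial of degree $k$. The proof of Lemma~\ref{constants} uses only this property and \eqref{cubic}, so (H4) holds. We have checked (H2) and (H3), and (H1) is trivial. Proposition~\ref{span} gives
    \[
        \dim \Hom_\cC(\one,\Sgo^{\otimes 2m}) \le |\Pi_m|.
    \]

    Suppose that $N$ is even. By \cite[Lem.~7.2, Cor.~7.7]{MS25}, the eigenvalues of $B$ are the $\beta_y$ with $|y| \le n$. Let $Q^y \in R$ be the corresponding spectral idempotents, and put $P^\eta = \sum_{y \equiv \eta} Q^y$. Multiply \eqref{cubic} by $Q_i^y$ on the left and by $Q_i^{y'}$ on the right. By \eqref{quad}, we find that $Q_i^y B_j Q_i^{y'}=0$ unless $y'=y \pm 1$. This proves \eqref{parity}. Since $\beta_{-y}=-\beta_y$, each $P_j^{\eta'}$ is an even polynomial in $B_j$, and so it commutes with $P_i^\eta$. We therefore have a homomorphism $\bU \to \End_\cC(\Sgo^{\otimes 3})$.

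    Take $Z_1=\kk$ and $Z_2 = \kk P^0 + \kk P^1$, and define $X^{(k)}$ by \eqref{dpD}. Then (H1)--(H4) hold. The roots of $g_k$ show that $X^{(k)}=0$ for $k>n$ and $X^{(n)}P^{n+1}=0$. For $m \ge 1$, the space $Z_{2m}\cu^{\otimes m}$ is spanned by the elements $\prod_{l=1}^{m-1} P_{2l}^{\zeta_l}\, \cu^{\otimes m}$ with $\zeta_l \in \Z/2\Z$. Such an element is killed by $X^{(\pi)}$ unless $\zeta_l \equiv n$ whenever $\pi(2l,2)=n$. Proposition~\ref{span} gives $\End_\cC(\one)=\kk$ and
    \[
        \dim \Hom_\cC(\one,\Sgo^{\otimes 2m}) \le \tfrac12 |\Pi_m|,\qquad m \ge 1.
    \]

    By Theorem~\ref{main}, the space of $U_q(\fso(N))$-invariants in $S^{\otimes 2m}$ has dimension $|\Pi_m|$. For even $N$ and $m \ge 1$, the generator of $\Z/2\Z$ exchanges the invariants in $S_0 \otimes S^{\otimes (2m-1)}$ with those in $S_1 \otimes S^{\otimes (2m-1)}$, so the $U_q(N)$-invariants have half this dimension. In each case, our upper bound is the dimension of the target. Since $\bF$ is full \cite[Th.~7.10]{MS25}, it is bijective on these spaces. For odd $\ell$, the source is zero.
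\end{proof}

\begin{rem}
    The additional relation imposed in \cite{MS25} for odd $N$ lies in the kernel of $\bF$, and so does $A_{N+1}$. Both are therefore consequences of \eqref{fierz}.
\end{rem}

\appendix

\section{Proof of Proposition~\ref{wenzl}} \label{app}

Unwinding \eqref{Bdef}, we have
\[
    B = \beta_0 K^{\boxtimes n} + \sum_{l=1}^n 1^{\boxtimes (l-1)} \boxtimes J \boxtimes K^{\boxtimes (n-l)}.
\]

\begin{proof}[Proof that $B$ is a module map]
    Clearly $B$ preserves weights. Let $i \ge 2$. The operators $e_i$ and $f_i$ involve only rows $i-1$ and $i$, and they commute with $K \boxtimes K$ on these rows. So it suffices to consider $L = J \boxtimes K + 1 \boxtimes J$.

    On these two rows, the columns $u_+ = (-,+)$ and $u_-=(+,-)$ span the two-dimensional $U_q(\mathfrak{sl}_2)$-module, while $z_+=(+,+)$ and $z_-=(-,-)$ span trivial modules. The vector $\Omega = u_- \otimes u_+ - q u_+ \otimes u_-$ is invariant. So is the form $\omega$ whose nonzero values are $\omega(u_- \otimes u_+)=1$ and $\omega(u_+ \otimes u_-)=-q$. For signs $a,b$, the definition of $L$ gives
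    \begin{gather*}
        L(u_a \otimes u_b) = \omega(u_a \otimes u_b)(z_+ \otimes z_- + p^{-1} z_- \otimes z_+), \\
        L(z_+ \otimes z_-) = \Omega,\qquad L(z_- \otimes z_+) = p^{-1}\Omega,\qquad L(z_a \otimes z_a)=0, \\
        L(u_a \otimes z_b) = z_b \otimes u_a,\qquad L(z_b \otimes u_a) = u_a \otimes z_b.
    \end{gather*}
    Each of these formulas defines a $U_q(\mathfrak{sl}_2)$-module map.

    It remains to treat $i=1$. In type $D$, changing all signs in the first row commutes with $B$ and exchanges $e_1,f_1$ with $e_2,f_2$. In type $B$, the first row enters $B$ only through
    \[
        \beta_0 K + J = \beta_0 + (J - vE_+ - v^{-1}E_-).
    \]
    The term in parentheses is $-v^{-1}\Omega\omega$, where now $q$ is replaced by $v$ and $u_\pm$ by $\pm$. It therefore commutes with $e_1$ and $f_1$.
\end{proof}

\begin{proof}[Proof of \eqref{cubic} and \eqref{parity}]
    Flipping a row at position $j$ keeps it mixed there and changes whether it is mixed at an adjacent position. This gives \eqref{parity}.

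    For \eqref{cubic}, we use induction on $n$. The case $n=0$ is the identity $(2+[2])\beta_0^3=\beta_0$. Write $J = J^+ + J^-$, where $J^\pm = E_\pm J$. On a single row of length three, for $\{i,j\}=\{1,2\}$, we have
    \begin{gather*}
        K_iJ_i^\pm = p^{\pm 1}J_i^\pm,\qquad J_i^\pm K_i = p^{\mp 1}J_i^\pm,\qquad K_jJ_i^\pm = p^{\mp 1} J_i^\pm K_j, \\
        J_iJ_jJ_i=0,\qquad J_i^2J_j + J_jJ_i^2 = J_j,\qquad K_i-1 = (K_i-1)J_i^2.
    \end{gather*}
    In particular, $K_iJ_i+J_iK_i = -[2]J_i$. Substitute \eqref{Bdef} into the left side of \eqref{cubic}. By induction, the terms that are cubic in the operators on the first $n-1$ rows sum to $B_j \boxtimes K_i^2K_j$. The monomials in these operators then have the following coefficients on the last row:
    \begin{align*}
        B_i^2 &: \quad K_i^2J_j + [2]K_iJ_jK_i + J_jK_i^2 = 0, \\
        B_iB_j &: \quad [2](K_iK_jJ_i - J_iK_j) = 0, \\
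        B_jB_i &: \quad [2](J_iK_iK_j - K_jJ_i) = 0, \\
        B_i &: \quad [2]\big( (K_i-1)J_jJ_i + J_iJ_j(K_i-1) \big) = 0, \\
        B_j &: \quad (K_i^2 + [2]J_i^2K_i + 2J_i^2)K_j = K_j, \\
        1 &: \quad J_i^2J_j + J_jJ_i^2 = J_j.
    \end{align*}
    The first and fifth lines use $p^{\pm 2} + [2]p^{\pm 1} + 1=0$. The total is $B_j \boxtimes K_j + 1 \boxtimes J_j = B_j$.
\end{proof}

\begin{thebibliography}{BERT21}

\bibitem[And92]{And92} H.~H. Andersen. Tensor products of quantized tilting modules. \emph{Comm. Math. Phys.}, 149:149--159, 1992.

\bibitem[BaW18]{BaW18} H.~Bao and W.~Wang. A new approach to Kazhdan--Lusztig theory of type $B$ via quantum symmetric pairs. \emph{Ast\'erisque}, 402, 2018.

\bibitem[BeW18]{BeW18} C.~Berman and W.~Wang. Formulae of $\imath$-divided powers in $\mathbf{U}_q(\mathfrak{sl}_2)$. \emph{J. Pure Appl. Algebra}, 222:2667--2702, 2018.

\bibitem[BER24]{BER24} E.~Bodish, B.~Elias, and D.~E.~V. Rose. Spin link homology. 2024. arXiv:2407.00189.

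\bibitem[BER26]{BER26} E.~Bodish, B.~Elias, and D.~E.~V. Rose. Type $B$ webs. 2026. arXiv:2607.13252.

\bibitem[BERT21]{BERT21} E.~Bodish, B.~Elias, D.~E.~V. Rose, and L.~Tatham. Type $C$ webs. 2021. arXiv:2103.14997.

\bibitem[BT25]{BT25} E.~Bodish and D.~Tubbenhauer. Orthogonal webs and semisimplification. \emph{Comb. Theory}, 5(3):Paper No.~12, 2025.

\bibitem[BoW25]{BoW25} E.~Bodish and H.~Wu. Webs for the quantum orthogonal group. \emph{Adv. Math.}, 480:Paper No.~110514, 2025.

\bibitem[CKM14]{CKM14} S.~Cautis, J.~Kamnitzer, and S.~Morrison. Webs and quantum skew Howe duality. \emph{Math. Ann.}, 360:351--390, 2014.

\bibitem[CLW21]{CLW21} X.~Chen, M.~Lu, and W.~Wang. Serre--Lusztig relations for $\imath$quantum groups. \emph{Comm. Math. Phys.}, 382:1015--1059, 2021.

\bibitem[Dot03]{Dot03} S.~Doty. Presenting generalized $q$-Schur algebras. \emph{Represent. Theory}, 7:196--213, 2003.

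\bibitem[Eli15]{Eli15} B.~Elias. Light ladders and clasp conjectures. 2015. arXiv:1510.06840.

\bibitem[Fon12]{Fon12} B.~Fontaine. Generating basis webs for $\mathrm{SL}_n$. \emph{Adv. Math.}, 229:2792--2817, 2012.

\bibitem[GK91]{GK91} A.~M. Gavrilik and A.~U. Klimyk. $q$-deformed orthogonal and pseudo-orthogonal algebras and their representations. \emph{Lett. Math. Phys.}, 21:215--220, 1991.

\bibitem[HKP26]{HKP26} S.~Hopkins, J.~Kim, and S.~Pfannerer. Cyclic sieving for staircase plane partitions via crystals and electrical networks. 2026. arXiv:2607.14028.

\bibitem[Jan96]{Jan96} J.~C. Jantzen. \emph{Lectures on quantum groups}. American Mathematical Society, 1996.

\bibitem[Kup96]{Kup96} G.~Kuperberg. Spiders for rank 2 Lie algebras. \emph{Comm. Math. Phys.}, 180:109--151, 1996.

\bibitem[LZ15]{LZ15} G.~I. Lehrer and R.~B. Zhang. The Brauer category and invariant theory. \emph{J. Eur. Math. Soc.}, 17:2311--2351, 2015.

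\bibitem[Liu15]{Liu15} Z.~Liu. Yang--Baxter relation planar algebras. 2015. arXiv:1507.06030.

\bibitem[Lus10]{Lus10} G.~Lusztig. \emph{Introduction to quantum groups}. Birkh\"auser, 2010. Reprint of the 1994 edition.

\bibitem[MS25]{MS25} P.~J. McNamara and A.~Savage. The quantum spin Brauer category. 2025. arXiv:2504.16618.

\bibitem[PPSS22]{PPSS22} J.~Pappe, S.~Pfannerer, A.~Schilling, and M.~C. Simone. Promotion and growth diagrams for fans of Dyck paths and vacillating tableaux. 2022. arXiv:2212.13588.

\bibitem[Par94]{Par94} J.~Paradowski. Filtrations of modules over the quantum algebra. \emph{Proc. Sympos. Pure Math.}, 56, Part 2:93--108, 1994.

\bibitem[Rin91]{Rin91} C.~M. Ringel. The category of modules with good filtrations over a quasi-hereditary algebra has almost split sequences. \emph{Math. Z.}, 208:209--223, 1991.

\bibitem[Wen12]{Wen12} H.~Wenzl. On centralizer algebras for spin representations. \emph{Comm. Math. Phys.}, 314:243--263, 2012.

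\bibitem[Wen20]{Wen20} H.~Wenzl. Dualities for spin representations. 2020. arXiv:2005.11299.

\bibitem[Wes08]{Wes08} B.~W. Westbury. Invariant tensors for the spin representation of $\mathfrak{so}(7)$. \emph{Math. Proc. Cambridge Philos. Soc.}, 144:217--240, 2008.

\bibitem[Wes10]{Wes10} B.~W. Westbury. Recoupling theory for quantum spinors. 2010. arXiv:1007.2579.

\end{thebibliography}

\end{document}
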